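\documentclass[reqno, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand \R {\mathbb{R}}
\newcommand \Ex {\mathbb{E}}
\newcommand \Oh {\mathcal{O}}
\newcommand \D {\partial}
\newcommand \eps {\varepsilon}

\DeclareMathOperator \Tr {Tr}
\DeclareMathOperator \vol {vol}
\DeclareMathOperator \area {area}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}

\numberwithin{equation}{section}

\title{Spectral uniqueness of anisotropic semiclassical oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every harmonic oscillator on $\R^n$, and every anharmonic oscillator obtained by adding a multiple of $|x|^4$ to a quadratic polynomial, is determined by its semiclassical spectrum among smooth confining potentials which obey a mild gradient bound at infinity. No symmetry, analyticity or nonresonance is assumed. We use a trace invariant of high order to show that the unknown potential is a polynomial, and the first two invariants and the isoperimetric inequality to identify it.
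\end{abstract}
\maketitle

\section{Introduction}

This paper is about recovering a potential $V$ from the eigenvalues of $-h^2\Delta+V$, when all that is known in advance is that $V$ belongs to the class
\begin{equation}\label{e:class}
\Big\{V\in C^\infty(\R^n;\R)\colon \lim_{|x|\to\infty}V=\infty,\ \ |\nabla V|\le C(1+|V|)^\theta \textrm{ for some } C>0,\ \theta<1\Big\}.
\end{equation}
The gradient bound is a restriction only near infinity, and nothing is asked of the higher derivatives. It holds, for example, if the Hessian of $V$ is bounded above, or if $V$ is the sum of an elliptic polynomial and a function with bounded gradient. Here a polynomial of degree $m\ge2$ is called elliptic if its homogeneous part of degree $m$ is positive away from the origin.

We show that harmonic and quartic oscillators, however anisotropic, can be recognized in this class from their spectra.

Let $n\ge2$, and list the eigenvalues of $-h^2\Delta+V$ with multiplicity as $E_0(V,h)\le E_1(V,h)\le\cdots$. We say that the spectra of $V$ and $V_0$ agree up to $\Oh(h^\infty)$ if, for every $\lambda$ and $N$, we have $E_k(V,h)-E_k(V_0,h)=\Oh(h^N)$ as $h\to0$, uniformly over those $k$ for which one of the two eigenvalues is at most $\lambda$.

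\begin{thm}
Let $V_0$ be an elliptic polynomial of degree $m$ and let $V$ belong to the class \eqref{e:class}. If the spectra of $V$ and $V_0$ agree up to $\Oh(h^\infty)$, then $V$ is a polynomial of degree $m$. If in addition
\[
V_0(x)=g|x|^4+q(x),\qquad g\ge0,\quad \deg q\le2,
\]
then $V=V_0\circ\kappa$ for some isometry $\kappa$ of $\R^n$.
\end{thm}

When $g>0$ the polynomial $q$ is arbitrary, so the Theorem covers double wells and potentials with no symmetry at all. The case $g=0$ is the following.

\begin{cor}
Let $0<\omega_1\le\dots\le\omega_n$. If $V$ belongs to the class \eqref{e:class} and its spectrum agrees with that of $\omega_1^2x_1^2+\dots+\omega_n^2x_n^2$ up to $\Oh(h^\infty)$, then $V$ equals this potential in suitable Euclidean coordinates.
\end{cor}

We have not been able to remove the gradient bound in general. We can do so when the frequencies are comparable and the lowest eigenvalues are known exactly.

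\begin{prop}
Let $0<\omega_1\le\dots\le\omega_n\le2\omega_1$, and let $V$ be any smooth potential tending to infinity. If the lowest $n+1$ eigenvalues of $V$ equal those of $\omega_1^2x_1^2+\dots+\omega_n^2x_n^2$ for all $h$ in an open interval, then $V$ equals this potential in suitable Euclidean coordinates.
\end{prop}

Uniqueness results in inverse spectral theory have mostly been of two kinds, as described in the survey \cite{dh}. A radial object can often be recognized within a very large class, because it is extremal for an isoperimetric inequality. A nonradial object is usually recognized only among competitors which are analytic and have some symmetry. For domains, a notable exception is the theorem of Hezari and Zelditch \cite{hz} that ellipses of small eccentricity are determined among smooth plane domains. The Corollary addresses the corresponding question for Schr\"odinger operators, in all dimensions and for all eccentricities.

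A single value of $h$ is not enough, by the isospectral deformations of the harmonic oscillator due to McKean and Trubowitz \cite{mt}. Even the semiclassical spectrum up to $\Oh(h^\infty)$ fails to determine some smooth potentials, as shown in dimension one by Colin de Verdi\`ere \cite{c11} and Guillemin and Hezari \cite{gh}. For positive results in dimension one, see \cite{c11,gw}.

In higher dimensions, the closest earlier work is that of Datchev, Hezari and Ventura \cite{dhv}. They prove that radial increasing potentials, and in particular the isotropic oscillator, are determined among smooth potentials, with no gradient bound. For nonradial wells, Guillemin and Uribe \cite{gu} treat analytic potentials which are even in each variable and have a unique minimum with rationally independent frequencies. The symmetry assumptions have been weakened by Hezari \cite{he}, and recently by Wang \cite{wa} and, for generic potentials, by Wei \cite{we}. These methods recover Taylor coefficients at the bottom of a single well, and so they do not separate $V_0$ from a smooth potential with the same Taylor series. We do not know of a result in the literature which determines a nonradial potential, in arbitrary dimension, within a class defined without analyticity, symmetry or genericity.

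The theorem of \cite{dhv} is local in energy: the spectrum below $\lambda_0$ determines the well below $\lambda_0$. This is false for anisotropic oscillators. Indeed, the identity
\[
\frac1{\sinh t\,\sinh4t}=\frac1{\sinh2t\,\sinh3t}+\frac1{\sinh3t\,\sinh4t}
\]
says that the spectrum of $x_1^2+16x_2^2$ is the union, with multiplicities, of the spectra of $4x_1^2+9x_2^2$ and $9x_1^2+16x_2^2$. Given $\lambda_0>0$, choose $V$ in the class \eqref{e:class} such that $\{V\le\lambda_0+1\}$ consists of two disjoint filled ellipses, on which $V$ agrees with translates of the last two potentials. By Agmon estimates \cite[Chapter 6]{ds}, this double well has the same eigenvalues below $\lambda_0$ as $x_1^2+16x_2^2$, up to $\Oh(h^\infty)$. Adding the same extra variables to all three oscillators gives examples in every dimension. A proof of the Corollary must therefore use arbitrarily high energies.

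Our proof takes from \cite{dhv} the idea of comparing the first two trace invariants by means of the isoperimetric inequality. There the comparison is made on each level set, which requires the level sets of $V_0$ to be spheres. We make it instead in the limit of infinite energy. To pass from this limit back to $V$ we first show that $V$ is a polynomial, using the observation that the $j$th trace invariant of $V_0$, suitably normalized, tends to zero at high energy once $j$ is large. That heat invariants control Sobolev norms through interpolation inequalities is known from work on compactness of isospectral potentials \cite{br,do}; see also \cite{sm}. We need a version of this which is localized in energy. Only finitely many invariants are used. For example, in the Corollary with $\theta=1/2$, it is enough to know the spectrum up to $o(h^{2j})$, where $j=\lfloor n/2\rfloor+3$, along a sequence $h\to0$.

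\section{Review of semiclassical trace formulas}\label{s:trace}

Let $V$ be a smooth potential tending to infinity, and let $P=-h^2\Delta+V$. For $f\in C_0^\infty(\R)$ put
\[
\Phi(s)=\int_{\R^n}f(|\xi|^2+s)\,d\xi.
\]
The trace formula we use is the expansion, as $h\to0$,
\begin{equation}\label{e:trace}
\Tr f(P)\sim\frac1{(2\pi h)^n}\sum_{j=0}^\infty(-1)^jh^{2j}I_j(\Phi^{(j)},V),\qquad
I_j(\Psi,V)=\sum_{k=0}^{2j}\int\Psi^{(k)}(V)\,p_{j,k}(V)\,dx.
\end{equation}
To describe the coefficients, let $(\beta_s)_{0\le s\le1}$ be the Brownian bridge in $\R^n$ from $0$ to $0$, normalized by
\begin{equation}\label{e:bridge}
\Ex\, e^{i\xi\cdot(\beta_s-\beta_{s'})}=e^{-|s-s'|(1-|s-s'|)|\xi|^2}.
\end{equation}
Then, as formal Taylor series in $\eps$,
\begin{equation}\label{e:pjk}
\sum_{j=0}^\infty\eps^{2j}p_{j,k}(V)(x)=\frac1{k!}\,\Ex\left(\int_0^1\big[V(x+\eps\beta_s)-V(x)\big]ds\right)^k.
\end{equation}
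In particular $p_{j,0}=0$ for $j\ge1$. By Wick's formula, $p_{j,k}(V)$ is a universal linear combination of complete contractions of tensors
\begin{equation}\label{e:contr}
\nabla^{l_1}V\otimes\dots\otimes\nabla^{l_k}V,\qquad l_i\ge1,\quad l_1+\dots+l_k=2j.
\end{equation}

The existence of the expansion is due to Helffer and Robert \cite{hr}; see also \cite[Chapters 8 and 9]{ds}. No assumption on the derivatives of $V$ at infinity is needed. Indeed, by Agmon estimates, we may modify $V$ above the energies in the support of $f$, making it constant near infinity, at the cost of $\Oh(h^\infty)$. Colin de Verdi\`ere \cite{c12} shows that the terms can be written as derivatives of $\Phi$, evaluated at $V(x)$, times universal polynomials in the derivatives of $V$. He also shows that these polynomials are the ones in the expansion of the heat kernel on the diagonal, which corresponds to $f(s)=e^{-ts}$ and $\Phi(s)=(\pi/t)^{n/2}e^{-ts}$. Formula \eqref{e:pjk} is then read off from the Feynman--Kac formula
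\[
e^{-tP}(x,x)=(4\pi th^2)^{-n/2}\,\Ex\exp\left(-t\int_0^1V(x+\sqrt t\,h\beta_s)\,ds\right).
\]
Compare the computation of the heat invariants by Ba\~nuelos and S\'a Barreto \cite{bs}.

Suppose now that the spectra of $V$ and $V_0$ agree up to $\Oh(h^\infty)$. There are $\Oh(h^{-n})$ eigenvalues below any fixed energy, so the two expansions \eqref{e:trace} coincide. Since the potentials are bounded below, we may take $f$ in the space of smooth functions which vanish near $+\infty$. The map $f\mapsto\Phi$ is a bijection of this space, because its square is the map
\[
f\mapsto\frac{\pi^n}{(n-1)!}\int_0^\infty r^{n-1}f(\cdot+r)\,dr,
\]
whose inverse is $\pi^{-n}(-d/ds)^n$. Differentiation is also a bijection of this space. Hence
\begin{equation}\label{e:inv}
I_j(\Psi,V)=I_j(\Psi,V_0)
\end{equation}
for all smooth $\Psi$ vanishing near $+\infty$, and by mollification for all such $\Psi$ of class $C^{2j}$.

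From \eqref{e:pjk} we have $p_{0,0}=1$, $p_{1,1}=\frac16\Delta V$ and $p_{1,2}=\frac1{12}|\nabla V|^2$. After an integration by parts, the first two invariants are $\int\Psi(V)dx$ and $-\frac1{12}\int\Psi''(V)|\nabla V|^2dx$. They determine the pushforwards by $V$ of the measures $dx$ and $|\nabla V|^2dx$, so that
\begin{equation}\label{e:two}
\int\varphi(V)\,dx=\int\varphi(V_0)\,dx,\qquad\int\varphi(V)|\nabla V|^2dx=\int\varphi(V_0)|\nabla V_0|^2dx
\end{equation}
for every Borel function $\varphi\ge0$. These are the invariants used in \cite{gw,dhv}.

\section{Proof of Theorem}\label{s:main}

By \eqref{e:two} the two potentials have the same minimum. We subtract it from both, so that $\min V=\min V_0=0$. Since $V_0$ is elliptic, for $\lambda\ge1$ we have
\begin{equation}\label{e:elliptic}
\vol\{V<\lambda\}=\vol\{V_0<\lambda\}\le C\lambda^{n/m},\qquad|\nabla^lV_0|\le C_l\lambda^{1-l/m}\ \textrm{ on }\{V_0<\lambda\}.
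\end{equation}

We first show that $V$ is a polynomial. Let $j\ge2$ and $\Psi(s)=(1-s)_+^{2j+2}$. There is a constant $C$, depending only on $j$ and $n$, such that every smooth $U\ge0$ which tends to infinity satisfies
\begin{equation}\label{e:coercive}
\int_{\{U<1/2\}}|\nabla^jU|^2dx\le C\,|I_j(\Psi,U)|+C\int_{\{U<1\}}|\nabla U|^{2j}dx.
\end{equation}
The proof of this estimate is postponed to \S\ref{s:higher}.

We apply \eqref{e:coercive} to $U=V/\lambda$. Since $p_{j,k}$ is homogeneous of degree $k$, we have $I_j(\Psi,V/\lambda)=I_j(\Psi(\cdot/\lambda),V)$. Hence \eqref{e:inv}, \eqref{e:contr} and \eqref{e:elliptic} give
\[
I_j(\Psi,V/\lambda)=I_j(\Psi,V_0/\lambda)=\Oh(\lambda^{(n-2j)/m}).
\]
By the gradient bound in \eqref{e:class}, the last integral in \eqref{e:coercive} is $\Oh(\lambda^{n/m-2j(1-\theta)})$. Therefore
\[
\int_{\{V<\lambda/2\}}|\nabla^jV|^2dx\le C\lambda^{2+n/m}\left(\lambda^{-2j/m}+\lambda^{-2j(1-\theta)}\right).
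\]
Fix $j$ so large that the right side tends to zero as $\lambda\to\infty$. The left side increases to $\int_{\R^n}|\nabla^jV|^2dx$, so $\nabla^jV=0$ and $V$ is a polynomial. This is the only place where the gradient bound is used.

We next find the degree $d$ of $V$. Since $V\le C(1+|x|)^d$, we have $\vol\{V<\lambda\}\ge c\lambda^{n/d}$ for large $\lambda$, and \eqref{e:elliptic} gives $d\ge m$. For the reverse inequality, let $W$ and $W_0$ be the homogeneous parts of highest degree of $V$ and $V_0$, and put
\[
V_\lambda(x)=\lambda^{-1}V(\lambda^{1/m}x),\qquad u_\lambda=(1-V_\lambda)_+.
\]
The same rescaling of $V_0$ converges locally to $W_0$, with uniformly bounded sublevel sets. So \eqref{e:two} shows that $\vol\{u_\lambda>0\}$ is bounded, and that as $\lambda\to\infty$
\begin{equation}\label{e:limits}
\int u_\lambda\,dx\to\int(1-W_0)_+dx>0,\qquad\int|\nabla u_\lambda|^2dx\to\int_{\{W_0<1\}}|\nabla W_0|^2dx.
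\end{equation}
By Cauchy--Schwarz, $u_\lambda$ is bounded in $W^{1,1}(\R^n)$.

We now use the isoperimetric inequality in its local form, in the manner of Lieb's translation lemma \cite{li}. Tile $\R^n$ by unit cubes $K$, fix $\eta>0$, and call $K$ \emph{occupied} if $\vol(K\cap\{V_\lambda<1\})\ge\eta$. If $K$ is not occupied, then H\"older's inequality and the Sobolev inequality on $K$ give
\[
\int_Ku_\lambda\,dx\le\eta^{1/n}\|u_\lambda\|_{L^{n/(n-1)}(K)}\le C\eta^{1/n}\|u_\lambda\|_{W^{1,1}(K)}.
\]
Summing, we obtain
\begin{equation}\label{e:cubes}
\sum_{K\textrm{ not occupied}}\int_Ku_\lambda\,dx\le C\eta^{1/n},
\end{equation}
with $C$ independent of $\eta$ and of large $\lambda$. By \eqref{e:limits}, if $\eta$ is small then there is an occupied cube for every large $\lambda$.

On an occupied cube we have $0\le V_\lambda<1$ on a set of measure at least $\eta$. It follows that
\begin{equation}\label{e:remez}
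|\nabla^lV_\lambda|\le C_\eta\ \textrm{ on every occupied cube},\qquad0\le l\le d.
\end{equation}
Otherwise, translating the cubes to the origin, normalizing, and passing to a subsequence, we would obtain a nonzero polynomial of degree at most $d$ which vanishes on a set of measure at least $\eta$. Since $\nabla^dV_\lambda=\lambda^{d/m-1}\nabla^dW$ is a nonzero constant tensor, \eqref{e:remez} gives $d\le m$. This proves the first assertion of the Theorem.

Suppose now that $V_0=g|x|^4+q$. If $g=0$, then $V$ is a quadratic polynomial which tends to infinity and has minimum zero. In suitable coordinates it is $\sum\omega_i^2x_i^2$ with $0<\omega_1\le\dots\le\omega_n$, and its eigenvalues are $h\sum(2k_i+1)\omega_i$ for integers $k_i\ge0$. The same is true of $V_0$. Dividing by $h$ and subtracting the lowest eigenvalue, we see that the spectrum determines the numbers $\sum k_i\omega_i$, with multiplicities. These determine the frequencies one after another, since $\omega_{l+1}$ is the least number left when the sums involving only $\omega_1,\dots,\omega_l$ are removed. This settles the case $g=0$, and with it the Corollary.

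From now on $g>0$, so that $m=4$ and $W_0=g|x|^4$. We claim that $W=W_0$. Since $V_\lambda\to W$ locally uniformly with all derivatives, we have $W\ge0$, and Fatou's lemma and \eqref{e:limits} give
\begin{equation}\label{e:fatou}
\int(1-W)_+dx\le\int(1-W_0)_+dx,\qquad\int_{\{W<1\}}|\nabla W|^2dx\le\int_{\{W_0<1\}}|\nabla W_0|^2dx.
\end{equation}
The first integral is finite, so $W$ is not invariant under translation in any direction. This means that the linear map $x\mapsto\nabla^3W(x)$ is injective: if it vanishes at $e$, then the homogeneous cubic $e\cdot\nabla W$ is zero. Now $\nabla^3V_\lambda=\nabla^3W+\Oh(\lambda^{-1/4})$ uniformly on $\R^n$. By \eqref{e:remez}, the occupied cubes therefore lie in a ball which depends on $\eta$ but not on $\lambda$. Letting $\lambda\to\infty$ and using \eqref{e:limits} and \eqref{e:cubes}, we find
\[
\int(1-W_0)_+dx\le\int(1-W)_+dx+C\eta^{1/n}.
\]
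Since $\eta$ is arbitrary, the first inequality in \eqref{e:fatou} is an equality.

Let $\rho=(W/g)^{1/4}$. This function is homogeneous of degree one, and it is smooth off its zero set, which has measure zero. Let $\Omega=\{\rho<1\}$ and let $B$ be the unit ball. In polar coordinates, the two relations just obtained become
\[
\vol\Omega=\vol B,\qquad\int_\Omega|\nabla\rho|^2dx\le\vol B.
\]
We now argue as in \cite{dhv}. The isoperimetric inequality holds for all sets of finite volume, bounded or not \cite[Theorem 14.1]{ma}. Together with the coarea formula, homogeneity and Cauchy--Schwarz, it gives
\[
n\vol B\le\area\D\Omega=n\int_\Omega|\nabla\rho|\,dx\le n(\vol\Omega)^{1/2}\left(\int_\Omega|\nabla\rho|^2dx\right)^{1/2}\le n\vol B.
\]
Equality holds throughout, so $|\nabla\rho|=1$ wherever $\rho>0$. By Euler's identity, $\rho=x\cdot\nabla\rho\le|x|$ at such points. Since $\vol\Omega=\vol B$, we conclude that $\rho=|x|$, which proves the claim.

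It remains to identify the terms of lower order. Write
\[
V=g|x|^4+Y(x)+x\cdot Ax+b\cdot x+c,\qquad V_0=g|x|^4+x\cdot A_0x+b_0\cdot x+c_0,
\]
with $Y$ a homogeneous cubic and $A$, $A_0$ symmetric. Every homogeneous cubic is a harmonic one plus $|x|^2$ times a linear function, and translating by $a$ adds $4g|x|^2a\cdot x$ to $Y$. So we may assume $\Delta Y=0$, and then $\Delta V=4(n+2)g|x|^2+2\Tr A$. By \eqref{e:two}, the integrals
\[
\int e^{-tV}dx,\qquad\int e^{-tV}\Delta V\,dx=t\int e^{-tV}|\nabla V|^2dx
\]
are the same for $V$ and $V_0$. Put $t=\eps^4$ and replace $x$ by $x/\eps$. We find that the entire functions of $\eps$
\begin{equation}\label{e:entire}
\int e^{-S_\eps}dx,\qquad\int e^{-S_\eps}\big(4(n+2)g|x|^2+2\eps^2\Tr A\big)dx
\end{equation}
are the same for $V$ and $V_0$, where
\[
S_\eps=g|x|^4+\eps Y+\eps^2x\cdot Ax+\eps^3b\cdot x+\eps^4c.
\]
Their Taylor coefficients involve the moments $M_k=\int|x|^ke^{-g|x|^4}dx$, which satisfy
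\begin{equation}\label{e:moments}
M_{k+4}=\frac{n+k}{4g}M_k.
\end{equation}

Let $y$ be half the mean value of $Y^2$ on the unit sphere, and let $\tau=(\Tr A-\Tr A_0)/n$. Comparing the coefficients of $\eps^2$ in \eqref{e:entire} gives
\[
yM_6-\tau M_2=0,\qquad4(n+2)g\,(yM_8-\tau M_4)+2n\tau M_0=0.
\]
By \eqref{e:moments}, the first equation says that $\tau=(n+2)y/(4g)\ge0$, and the second becomes $2(n+2)yM_4+2n\tau M_0=0$. Hence $Y=0$ and $\Tr A=\Tr A_0$.

It now follows from \eqref{e:entire} that $\int|x|^le^{-S_\eps}dx$ is the same for $V$ and $V_0$ when $l=0$ and $l=2$. Put
\[
\sigma_k=\Tr A^k\quad(k\ge1),\qquad\gamma_2=c,\qquad\gamma_k=b\cdot A^{k-3}b\quad(k\ge3),
\]
and give $\sigma_k$ and $\gamma_k$ the weight $k$. The coefficient of $\eps^{2k}$ in $\int|x|^le^{-S_\eps}dx$ is
\[
\sum_{i+3p+2r=k}\frac{(-1)^{i+r}c^r}{i!\,(2p)!\,r!}\,M_{2i+2p+l}\,\big\langle(x\cdot Ax)^i(b\cdot x)^{2p}\big\rangle,
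\]
where the brackets denote the mean value on the unit sphere. This mean value is a positive multiple of the Gaussian one. By Wick's formula it is a polynomial in the $\sigma$'s and $\gamma$'s of weight $i+3p$, with nonnegative coefficients. The monomial $\sigma_k$ arises exactly from $(i,p,r)=(k,0,0)$. The monomial $\gamma_k$ arises exactly from $(k-3,1,0)$ if $k\ge3$, and from $(0,0,1)$ if $k=2$. So for $k\ge2$ the coefficient has the form
\[
\mu_kM_{2k+l}\,\sigma_k+\nu_kM_{2k-4+l}\,\gamma_k+\big(\textrm{a polynomial in the $\sigma_i$ and $\gamma_i$ with }i<k\big),
\]
where $\mu_k$ and $\nu_k$ are nonzero and independent of $l$. By \eqref{e:moments}, $M_{2k}/M_{2k-4}\ne M_{2k+2}/M_{2k-2}$, so the two equations for $l=0$ and $l=2$ can be solved for $\sigma_k$ and $\gamma_k$. By induction, all the $\sigma_k$ and $\gamma_k$ are the same for $V$ and $V_0$.

Thus $c=c_0$, the matrices $A$ and $A_0$ have the same eigenvalues with the same multiplicities, and the components of $b$ and $b_0$ in corresponding eigenspaces have the same lengths. Hence an orthogonal transformation takes $(A,b)$ to $(A_0,b_0)$, and the Theorem follows.

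\section{Analysis of the higher trace invariants}\label{s:higher}

Here we establish \eqref{e:coercive}. We first isolate the part of $I_j$ which is quadratic in the derivatives of $U$, and then absorb the rest by a weighted interpolation inequality. Constants in this section depend only on $j$ and $n$, and on a parameter $\delta$ where indicated.

By \eqref{e:contr}, $I_j(\Psi,U)$ is a linear combination of integrals
\begin{equation}\label{e:term}
\int\Psi^{(k)}(U)\,\D^{\alpha_1}U\cdots\D^{\alpha_k}U\,dx,\qquad|\alpha_i|\ge1,\quad|\alpha_1|+\dots+|\alpha_k|=2j.
\end{equation}
If we integrate by parts to remove a derivative from a factor of order at least two, we obtain integrals of the same form. They have $k$ factors, except for one with $k+1$ factors, in which the derivative falls on $\Psi^{(k)}(U)$. This is legitimate because $\Psi\in C^{2j+1}$ and $\Psi(U)$ has compact support. Call a universal linear combination of integrals \eqref{e:term} with $k\ge3$ a \emph{remainder}.

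The term of $I_j$ with $k=1$ is a multiple of
\[
\int\Psi'(U)\Delta^jU\,dx=-\int\Psi''(U)\nabla U\cdot\nabla\Delta^{j-1}U\,dx.
\]
This integral and the terms with $k=2$ are all of the form
\[
\int\Psi''(U)\,\nabla^i\Delta^aU\cdot\nabla^i\Delta^bU\,dx,\qquad i+a+b=j.
\]
If $a\ge1$, an integration by parts replaces $(i,a,b)$ by $(i+1,a-1,b)$, changes the sign, and produces a remainder. The same holds with $a$ and $b$ exchanged. Repeating this until $a=b=0$, we obtain
\begin{equation}\label{e:leading}
I_j(\Psi,U)=c_j\int\Psi''(U)|\nabla^jU|^2dx+R,
\end{equation}
where $R$ is a remainder and $c_j$ is a universal constant.

To see that $c_j\ne0$, note that the same integrations by parts prove \eqref{e:leading} when $U\in C_0^\infty(\R^n)$ and $\Psi(s)=s^2$. In that case $R=0$. By \eqref{e:pjk}, \eqref{e:bridge} and Plancherel's theorem, the left side is then the coefficient of $\eps^{2j}$ in
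\[
\int\Ex\left(\int_0^1U(x+\eps\beta_s)ds\right)^2dx=\frac1{(2\pi)^n}\int|\hat U(\xi)|^2\int_0^1\!\!\int_0^1e^{-\eps^2|s-s'|(1-|s-s'|)|\xi|^2}ds\,ds'\,d\xi.
\]
Consequently
\[
2c_j=\frac{(-1)^j}{j!}\int_0^1\!\!\int_0^1|s-s'|^j(1-|s-s'|)^jds\,ds'=\frac{(-1)^jj!}{(2j+1)!}\ne0.
\]

We may assume that every factor in every term of $R$ has order at most $j$. Indeed, if one factor has order greater than $j$, then the orders of the others add up to less than $j$. We can move derivatives off this factor until its order is $j$, and doing so never decreases the number of factors. Since $k\ge3$, each term then has a factor of order less than $j$.

We return to $\Psi(s)=(1-s)_+^N$, where $N=2j+2$. On the bounded set $\{U<1\}$ define
\[
w=1-U,\qquad d\mu=w^Ndx,\qquad D_l=\frac{|\nabla^lU|}w,\qquad y_l=\left(\int D_l^{2j/l}d\mu\right)^{1/(2j)},\quad1\le l\le j.
\]
Each $y_l$ is finite because $N>2j/l$, and the norm of $D_l$ in $L^{2j/l}(d\mu)$ is $y_l^l$. The integral displayed in \eqref{e:leading} equals $N(N-1)y_j^{2j}$. Since $|\Psi^{(k)}(U)|\le Cw^{N-k}$, H\"older's inequality bounds a term of $R$ whose factors have orders $l_1,\dots,l_k$ by
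\begin{equation}\label{e:holder}
C\int D_{l_1}\cdots D_{l_k}\,d\mu\le Cy_{l_1}^{l_1}\cdots y_{l_k}^{l_k}.
\end{equation}

We claim that, for every $\delta>0$,
\begin{equation}\label{e:interp}
y_l\le\delta y_j+C_\delta y_1,\qquad1\le l<j.
\end{equation}
We prove this by the usual integration by parts (see for example \cite[\S12]{ha}), keeping track of the weight. Let $2\le l<j$ and $r=2j/l>2$. Write
\[
y_l^{2j}=\int_{\{U<1\}}w^{N-r}|\nabla^lU|^{r-2}\,\nabla^lU\cdot\nabla(\nabla^{l-1}U)\,dx,
\]
and move the outer derivative off the last factor. There is no boundary term, since $w_+^{N-r}$ is of class $C^1$. Using $|\nabla w|=wD_1$ and then H\"older's inequality, we get
\[
\begin{split}
y_l^{2j}&\le C\int\left(D_l^{r-2}D_{l-1}D_{l+1}+D_l^{r-1}D_{l-1}D_1\right)d\mu\\
&\le Cy_l^{2j-2l}y_{l-1}^{l-1}y_{l+1}^{l+1}+Cy_l^{2j-l}y_{l-1}^{l-1}y_1.
\end{split}
\]
So either $y_l^{2l}\le2Cy_{l-1}^{l-1}y_{l+1}^{l+1}$ or $y_l^l\le2Cy_{l-1}^{l-1}y_1$. In both cases Young's inequality gives
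\begin{equation}\label{e:step}
y_l\le\delta y_{l+1}+C_\delta(y_{l-1}+y_1).
\end{equation}
It follows by induction on $l$ that $y_l\le\delta y_{l+1}+C_\delta y_1$ for all $\delta>0$ and $1\le l<j$. This is trivial for $l=1$. For $l\ge2$, we insert the inequality for $l-1$, with a sufficiently small parameter, into \eqref{e:step}, and absorb the resulting multiple of $y_l$ into the left side. Chaining these inequalities proves \eqref{e:interp}.

In the product \eqref{e:holder}, apply \eqref{e:interp} with parameter $\delta$ to one occurrence of a $y_l$ with $l<j$, and with parameter $1$ to all other such occurrences. By Young's inequality,
\[
|R|\le C(\delta y_j+C_\delta y_1)(y_j+y_1)^{2j-1}\le C'\delta y_j^{2j}+C'_\delta y_1^{2j}.
\]
Taking $\delta$ small and using \eqref{e:leading}, we arrive at
\[
y_j^{2j}\le C|I_j(\Psi,U)|+Cy_1^{2j}.
\]
Since $w\le1$ everywhere and $w>1/2$ on $\{U<1/2\}$, this implies \eqref{e:coercive}.

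\section{Proof of Proposition}

Here we use the equality case of an inequality of Bertlmann and Martin \cite{bm} between kinetic energy and spectral gaps, with coordinates chosen as in the work of Ashbaugh and Benguria \cite{ab}.

Since $\omega_n\le2\omega_1$, the lowest $n+1$ eigenvalues of the oscillator, and hence of $P=-h^2\Delta+V$, are
\[
E_0=h(\omega_1+\dots+\omega_n),\qquad E_i=E_0+2h\omega_i,\quad1\le i\le n.
\]
Fix $h$ in the given interval, and let $\psi_0,\dots,\psi_n$ be corresponding real orthonormal eigenfunctions, with $\psi_0>0$. For all $h'$ near $h$, the variational principle gives
\[
h'\sum_i\omega_i\le h'^2\|\nabla\psi_0\|^2+\int V\psi_0^2\,dx,
\]
with equality at $h'=h$. Differentiating there, we find
\begin{equation}\label{e:kinetic}
\|\nabla\psi_0\|^2=\frac1{2h}\sum_i\omega_i.
\end{equation}

By Agmon estimates, each $x_i\psi_0$ lies in the form domain of $P$. Translate so that $\int x\psi_0^2\,dx=0$, and let $v_k=\int x\psi_0\psi_k\,dx\in\R^n$. Choose unit vectors $e_n,\dots,e_1$ in this order, with $e_i$ orthogonal to $v_1,\dots,v_{i-1}$ and to $e_{i+1},\dots,e_n$. In the coordinates they define, $x_i\psi_0$ is orthogonal to $\psi_0,\dots,\psi_{i-1}$. Therefore
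\[
2h\omega_i\|x_i\psi_0\|^2\le\langle(P-E_0)x_i\psi_0,x_i\psi_0\rangle=h^2\int|\nabla x_i|^2\psi_0^2\,dx=h^2.
\]
On the other hand,
\[
\frac12=-\int x_i\psi_0\,\D_i\psi_0\,dx\le\|x_i\psi_0\|\,\|\D_i\psi_0\|.
\]
Together these give $\|\D_i\psi_0\|^2\ge\omega_i/(2h)$. By \eqref{e:kinetic}, equality holds in both inequalities for every $i$, and so $h\D_i\psi_0=-\omega_ix_i\psi_0$. Thus $\psi_0$ is a multiple of $\exp(-\sum\omega_ix_i^2/(2h))$, and
\[
V=E_0+h^2\frac{\Delta\psi_0}{\psi_0}=\omega_1^2x_1^2+\dots+\omega_n^2x_n^2.
\]

\end{document}
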